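# Agnostic Multi-Index Regression by Tail-Moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial-time approximation scheme is given for fitting a multi-index model to an arbitrary response when the covariate is standard Gaussian in $\mathbb R^d$. For every fixed $\mu>0$, the risk of the estimator is at most $(1+\mu)\,\mathrm{opt}+\epsilon$, where $\mathrm{opt}$ is the best risk in the model, and its cost is polynomial in both $d$ and $1/\epsilon$. The link function is unknown and is only subject to a regularity condition on its level sets. The result covers all neural networks of a fixed size, with any depth, weights and biases, and all Boolean functions of a fixed number of halfspaces. Known lower bounds exclude $\mu=0$. The method stems from Extreme-PLS: whenever the current fit is not accurate, the exceedances of the response over a random threshold are shown to carry a signal of constant size about a missing direction, however rare they are.

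## 1. Introduction

A multi-index model explains a response $Y$ through $k$ linear projections of a covariate $X\in\mathbb R^d$. Such models underlie Sliced Inverse Regression (Li, 1991) and include every neural network whose first layer has $k$ units. In the *agnostic* setting, the model is not assumed to hold, and an estimator is compared with the smallest risk $\mathrm{opt}$ in the model. Under a Gaussian design, reaching $\mathrm{opt}+\epsilon$ in time polynomial in $d$ and $1/\epsilon$ is already impossible for one halfspace or one rectified linear unit (ReLU). This holds for statistical query algorithms (Diakonikolas et al., 2021c), and for all algorithms under a lattice hardness assumption (Diakonikolas et al., 2023). The question is therefore which multiple of $\mathrm{opt}$ can be reached in polynomial time.

Much is known for a single index. Constant factors were obtained for halfspaces by Awasthi et al. (2017) and Diakonikolas et al. (2018), for a biased ReLU by Guo and Vijayaraghavan (2025), and for unknown monotone links by Wang et al. (2025). The factor $1+\mu$ was reached for homogeneous halfspaces by Daniely (2015), and for an unbiased ReLU by Diakonikolas et al. (2020).

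With several indices, the guarantees are weaker. The iterative subspace methods of Diakonikolas et al. (2025a,b) tolerate arbitrary responses, but their cost is exponential in a power of $1/\epsilon$. For intersections of $k$ halfspaces, their error is $k\,\tilde O(\mathrm{opt})+\epsilon$. The algorithm of Chen et al. (2021) for deep networks is also exponential in a power of $1/\epsilon$, and it assumes no noise and no biases. Positive combinations of ReLUs were recently learned in fully polynomial time (Diakonikolas et al., 2026a; Zheng, 2026). For arbitrary responses, the latter work multiplies the approximation error by a factor of order $k^3\log^{9/2}(2k/\epsilon)$. See also Diakonikolas et al. (2026b,c) for one-sided errors and log-concave designs. No approximation scheme polynomial in $d$ and $1/\epsilon$ appears to be known even for two arbitrary ReLUs, or for the intersection of two halfspaces.

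A different line of work comes from extreme-value statistics. Extreme-PLS (Bousebata et al., 2023) and its functional version (Girard and Pakzad, 2024) estimate an index by a weighted *tail-moment* of $X$, computed on the observations whose response exceeds a threshold; see also Aghbalou et al. (2024). In Extreme-PLS, the noise may be biased and dependent on the signal. It only has to contribute little to the extremes.

This idea is used below to obtain the factor $1+\mu$ for any fixed number of indices. The assumption on the noise is replaced by a dichotomy: either the current fit is accurate, or the signal accounts for a fixed share of the exceedances over a randomly drawn threshold. Weighted tail-moments then yield a subspace of bounded dimension that has constant correlation with a missing direction. Finally, a random update brings the dimension back to $k$ while contracting a volume. Only $O(\log(1/\epsilon))$ rounds are needed and each succeeds with constant probability, so the total cost is polynomial.

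Several tools are borrowed. Slicing along the current subspace and extracting directions from a gradient matrix follow Diakonikolas et al. (2021b, 2025a,b). The weights come from the filters of Diakonikolas et al. (2018, 2021a), and the polynomial majorant from the smoothing technique of Diakonikolas et al. (2010). Guessing a logarithmic number of updates was used for a single index by Wang et al. (2025).

Section 2 sets out the framework and the dichotomy. The estimator and its guarantees are given in Section 3, and applied to classical models in Section 4. All proofs are in Appendix A.

## 2. Theoretical framework

Let $(X,Y)$ take values in $\mathbb R^d\times\mathbb R$, with $X\sim\mathcal N(0,I_d)$. Fix $p\in\{1,2\}$ and define the risk $\mathcal R(h):=\mathbb E|Y-h(X)|^p$. The standard Gaussian measure of any Euclidean space is denoted by $\gamma$, and the norm of $L^2(\gamma)$ by $\|\cdot\|_\gamma$. The Euclidean and operator norms are both written $\|\cdot\|$, and $\Pi_V$ is the orthogonal projection onto $V$.

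**Definition 1** ($\mathcal F(k,\Gamma)$). Let $\Gamma\ge1$. A Borel set $A\subset\mathbb R^j$ is *$\Gamma$-regular* if
$$\gamma\{z:\operatorname{dist}(z,\partial A)\le\rho\}\le\Gamma\rho\quad\text{for all }\rho>0.$$
A Borel function $g:\mathbb R^k\to\mathbb R$ is *$\Gamma$-tame* if $\{g\circ T>t\}$ is $\Gamma$-regular for every $t\in\mathbb R$, every $j\le k$ and every affine map $T:\mathbb R^j\to\mathbb R^k$. The class $\mathcal F(k,\Gamma)$ consists of the functions $f(x)=g(B^\top x)$ with $g$ $\Gamma$-tame and $B\in\mathbb R^{d\times k}$.

The link $g$ need not be continuous. Tameness is preserved by linear substitutions, so one may assume that $k\le d$ and $B^\top B=I_k$. It is also preserved by truncation of the values of $g$, and by increasing affine changes of these values. Set $\mathrm{opt}:=\inf\{\mathcal R(f):f\in\mathcal F(k,\Gamma)\}$.

The method is described for $Y\in[0,1]$; the general case follows by truncation. Given $\mu,\epsilon\in(0,1)$, let
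$$\alpha:=(\mu/32)^2,\qquad \lambda:=\big\lceil16(\Gamma+3k)^2/\epsilon^2\big\rceil^{-1},\qquad J:=(2/\lambda^2)^k+1. \tag{1}$$
Let $V\subset\mathbb R^d$ be a subspace of dimension at most $k$, equipped with an orthonormal basis. Partition $V$ into the cubes of side $\lambda$ that tile $[-1/\lambda,1/\lambda)^{\dim V}$, and the complement of their union. These at most $J$ sets are the *slices* of $V$. For a slice $Q$, write $\mathbb P(Q):=\mathbb P(\Pi_VX\in Q)$, and let $\mathbb P_Q$ and $\mathbb E_Q$ denote conditioning on this event. The best risk among functions of the slice is
$$\mathcal R_V:=\sum_Q\mathbb P(Q)\min_{y}\mathbb E_Q|Y-y|^p .$$

For a threshold $s$, let $E_{Q,s}$ be the less probable of $\{Y>s\}$ and $\{Y\le s\}$ under $\mathbb P_Q$, the first being chosen in case of a tie. The *tail law* $\nu_{Q,s}$ is the law of $\Pi_{V^\perp}X$ under $\mathbb P_Q(\cdot\mid E_{Q,s})$. The pair $(Q,s)$ will be drawn with density proportional to
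$$\mathbb P(Q)\,\pi_Q(s),\qquad \pi_Q(s):=\mathbb E_Q\big(|Y-Y'|^{p-1}1_{\{Y\wedge Y'\le s<Y\vee Y'\}}\big), \tag{2}$$
where $Y'$ is an independent copy of $Y$ under $\mathbb P_Q$.

**Definition 2** (Informative law). Let $U$ be a subspace, of dimension at most $k$, of a Euclidean space. A probability $\nu$ on that space is *informative about $U$* if there is a set $A=\{x:\Pi_Ux\in A_0\}$, with $A_0\subset U$ $\Gamma$-regular and $\gamma(A)>0$, such that
$$\nu(A)\ge\gamma(A)+\alpha\qquad\text{and}\qquad\nu(\,\cdot\cap A)\le\alpha^{-1}\gamma(\,\cdot\mid A). \tag{3}$$

No lower bound on $\gamma(A)$ is imposed, and $\nu$ is arbitrary outside $A$. The first inequality forces $U\ne\{0\}$.

For $f=g(B^\top\cdot)$, the directions missing from $V$ form the space $U_V\subset V^\perp$. It is spanned by the left singular vectors of $\Pi_{V^\perp}B$ whose singular values are at least $\lambda$. The dichotomy reads as follows.

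**Proposition 1.** *Let $Y$ and $f\in\mathcal F(k,\Gamma)$ take values in $[0,1]$. Let $\dim V\le k$ and suppose that*
$$\mathcal R_V>(1+\mu)\mathcal R(f)+\epsilon. \tag{4}$$
*If $(Q,s)$ is drawn according to (2), then $\nu_{Q,s}$ is informative about $U_V$ with probability at least $\alpha$.*

## 3. Inference and consistency

Let $(h_a)$ denote the orthonormal Hermite polynomials, and let $m=O(k^2\Gamma^2\alpha^{-4})$ be the integer of Lemma 2 in the Appendix. Define
$$r_1:=\lceil16k/\alpha\rceil,\qquad L_1:=32/\alpha^2,\qquad H:=\max_{z\in\mathbb R^k,\ \|z\|^2\le64kL_1/\alpha}\ \sum_{|a|\le m}h_a(z)^2,$$
$$L_2:=\frac{16H}{\alpha^2},\qquad\beta:=\frac{\alpha^2}{32k\,9^m},\qquad c:=\Big(\frac{\beta}{mL_2}\Big)^{1/2},\qquad r:=r_1+\lceil c^{-2}\rceil.$$
None of these constants depends on $d$ or $\epsilon$. Set also $n:=\lceil128\alpha^{-2}(3d+3)^{2m}\rceil$ and $\theta:=\alpha\epsilon/(4J)$.

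Given points $x_1,\dots,x_n$ and weights $w_i\in[0,1]$, the weighted empirical tail-moment of a function $P$ is
$$\hat m(P):=\frac1n\sum_{i=1}^nw_iP(x_i).$$
To *downweight* by a function $\sigma\ge0$ is to multiply each positive weight $w_i$ by $1-\sigma(x_i)/\max_{j:w_j>0}\sigma(x_j)$. This cancels at least one weight, so it can occur at most $n$ times. Starting from $w_i\equiv1$, the *tail subspace* $S:=S_1+S_2$ is computed in three stages.

- **(a)** While the $r_1$-th largest eigenvalue of $\hat m(xx^\top)$ exceeds $L_1$, downweight by $\sigma(x)=\sum_{j\le r_1}\langle v_j,x\rangle^2/\tau_j$. Here $v_j$ are the leading unit eigenvectors and $\tau_j$ their eigenvalues. At termination, $S_1$ is the span of the $r_1$ leading eigenvectors.
- **(b)** While a polynomial $P$ of degree at most $m$ satisfies $\hat m(P^2)>L_2\|P\|_\gamma^2$, downweight by $P^2$. Finding $P$ is an eigenvalue problem in the Hermite basis.
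- **(c)** Let $\psi:=\sum_{|a|\le m}\hat m(h_a)h_a$ and $\mathcal G:=\int\nabla\psi\nabla\psi^\top\mathrm d\gamma$. Then $S_2$ is the span of the eigenvectors of $\mathcal G$ with eigenvalue at least $\beta$.

If the ambient dimension is less than $r_1$, then $S$ is taken to be the whole space.

A *run* starts from $M=0\in\mathbb R^{d\times k}$ and performs $\ell:=\lfloor4kc^{-2}\log(2/\lambda^2)\rfloor+1$ rounds on fresh observations. Each round records $V:=\operatorname{range}(M)$ and proceeds as follows.

1. Draw $(X,Y)$, let $Q$ be its slice, and wait for a second observation $(X',Y')$ in that slice. Accept with probability $|Y-Y'|^p$, and otherwise start again. Once a pair is accepted, draw $s$ uniformly between $Y$ and $Y'$.
2. Choose $\{Y>s\}$ or $\{Y\le s\}$ by a fair coin. Collect $n$ observations that lie in the slice $Q$ and in the chosen event. Compute the tail subspace $S\subset V^\perp$ of their projections onto $V^\perp$.
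3. Let $O\in\mathbb R^{d\times(k+r)}$ consist of an orthonormal basis of $V+S$, padded with zero columns. Replace $M$ by $[M,O]\,\Xi$, where $\Xi\in\mathbb R^{(2k+r)\times k}$ has independent standard Gaussian entries.

The run is stopped if step 1 or step 2 needs more than $4n/\theta$ observations. Independent runs are performed, in a number specified in A.3. The estimator $\hat f$ minimizes the empirical risk on a fresh sample, over all recorded subspaces $V$ and all functions of the slice of $V$ with values in $\{0,\lambda,2\lambda,\dots,1\}$.

### 3.1. Oracle inequality for the multi-index model

Costs are counted in real arithmetic, with Gaussian sampling and symmetric eigendecomposition as polynomial-time primitives.

**Theorem 1.** *Fix $k\ge1$, $\Gamma\ge1$, $\mu\in(0,1)$ and $p\in\{1,2\}$. There are constants $C_1=O(k^2\Gamma^2\mu^{-8})$ and $C_2=C_2(k,\Gamma,\mu)$, and an algorithm with the following property. Let $(X,Y)$ have any law such that $X\sim\mathcal N(0,I_d)$ and $\mathbb EY^4\le1$, and let $\epsilon,\delta\in(0,1)$. Using at most*
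$$d^{\,C_1}(2/\epsilon)^{C_2}\log^2(2/\delta)$$
*observations and operations, the algorithm returns a function $\hat f$ of at most $k$ linear projections such that, with probability at least $1-\delta$,*
$$\mathcal R(\hat f)\le(1+\mu)\,\mathrm{opt}+\epsilon.$$
*If $p=1$ and $Y\in\{0,1\}$, then $\hat f$ may be taken $\{0,1\}$-valued.*

**Remark 1** (On the factor $1+\mu$). The lower bounds quoted in Section 1 exclude $\mu=0$, even for $k=1$. Since $\mathrm{opt}\le1$, they also show that the exponent of $d$ must grow as $\mu\to0$ for statistical query algorithms. In this sense, an approximation scheme is the strongest guarantee that can be expected in polynomial time.

**Remark 2** (Limitations). The exponents are large, and no claim of practical efficiency is made. The cost is polynomial for a fixed model size, whereas the algorithms for positive combinations of ReLUs are also polynomial in the width. Several of the other methods cited above have a smaller exponent of $d$. Finally, $\hat f$ is a $k$-index regressogram and need not belong to $\mathcal F(k,\Gamma)$.

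### 3.2. A model-free result on the empirical tail-moments

The statistical ingredient of Theorem 1 involves neither the response nor the link function.

**Proposition 2.** *The tail subspace always satisfies $\dim S\le r$. Let $\nu$ be informative about $U$, in a space of dimension at most $d$, and let $x_1,\dots,x_n$ be independent with law $\nu$. Then, with probability at least $3/4$, some unit vector $u\in U$ satisfies $\|\Pi_Su\|\ge c$.*

**Remark 3** (The role of the weights). Given an event of small probability $b$, the unweighted tail-moments may be sizeable in a number of irrelevant directions that grows with $\log(1/b)$. Step 3 would then no longer succeed with constant probability. The weights make $r$ and $c$ independent of $b$. Stage (a) handles the case where $A$ lies far from the origin, which is the regime of Extreme-PLS. Stages (b) and (c) handle the remaining cases, such as thin sets.

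## 4. Illustration on classical models

Tameness may be checked through either of the following criteria.

**Proposition 3.** *(i) If every set $\{g>t\}$ is a Boolean combination of at most $N$ convex sets, then the Borel function $g$ is $8Nk^{1/4}$-tame. If these convex sets are halfspaces, then $g$ is $N$-tame.*

*(ii) If $(\vartheta,z)\mapsto g_\vartheta(z)$ is definable in the real field with exponentiation, then all the functions $g_\vartheta$ are $\Gamma$-tame for a common $\Gamma$.*

**Example 1** (ReLU networks). Consider a feedforward network with $N_0$ hidden units, any depth, and any weights and biases. It depends on $k\le N_0$ projections and is affine on each of at most $2^{N_0}$ convex activation regions, so (i) applies. Theorem 1 thus competes with the best network of size $N_0$. No condition is placed on signs, norms, conditioning or the Lipschitz constant.

**Example 2** (Classification). Let $Y\in\{0,1\}$ and $p=1$, so that $\mathcal R$ is the misclassification rate. Every Boolean function of $k$ affine halfspaces belongs to $\mathcal F(k,k)$. The factor $1+\mu$ is therefore reached for intersections, parities and decision trees of $k$ halfspaces.

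**Example 3** (Shape constraints). Criterion (i) covers all monotone links of one index, with $\Gamma=1$, and all convex links of $k$ indices.

**Example 4** (Smooth activations). Criterion (ii) covers any fixed architecture built on $k$ linear projections from sums, products, and sigmoid, tanh, softplus or softmax units.

## Appendix A. Technical results

Section A.1 gives a covariance inequality and a polynomial majorant, and proves Propositions 1 and 3. Proposition 2 is proved in A.2, and Theorem 1 in A.3.

### A.1. Preliminaries

Let $Y,G$ be bounded random variables. Set
$$b_s:=\mathbb P(Y>s)\wedge\mathbb P(Y\le s),\quad a_t:=\mathbb P(G>t)\wedge\mathbb P(G\le t),\quad\chi(s,t):=\operatorname{Cov}(1_{\{Y>s\}},1_{\{G>t\}}),$$
so that $|\chi(s,t)|\le a_t\wedge b_s$. Let $\mathcal I$ be the set of $s$ such that $|\chi(s,t)|>\alpha(a_t\vee b_s)$ for some $t$. By right-continuity, $t$ may be taken rational, so $\mathcal I$ is Borel. Define $\pi$ as in (2). The first lemma is in the spirit of covariance inequalities for mixing variables (Rio, 1993).

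**Lemma 1.** *For $p\in\{1,2\}$,*
$$\mathbb E|Y-G|^p\ge(1-8\sqrt\alpha)\min_y\mathbb E|Y-y|^p-\frac4{\sqrt\alpha}\int_{\mathcal I}\pi(s)\,\mathrm ds.$$

*Proof.* Let $y_0$ be a median of $Y$. For $s\ge y_0$, the event $\{Y>s,\,Y'\le y_0\}$ and its copy with $Y,Y'$ exchanged are disjoint, and have total probability at least $b_s$. For $s<y_0$, the same holds for $\{Y\le s,\,Y'\ge y_0\}$. Hence
$$\pi(s)\ge|s-y_0|^{p-1}b_s. \tag{5}$$

Let $p=1$, and write $x=\mathbb P(Y>s)$ and $x'=\mathbb P(G>s)$. Then
$$\mathbb P(1_{\{Y>s\}}\ne1_{\{G>s\}})=x(1-x')+x'(1-x)-2\chi(s,s)\ge a_s\vee b_s-2|\chi(s,s)|.$$
This is at least $(1-2\alpha)b_s$ for $s\notin\mathcal I$. The left-hand side integrates to $\mathbb E|Y-G|$, and $b_s$ integrates to $\mathbb E|Y-y_0|$. The claim follows from (5).

Let $p=2$. Since $\mathbb E(Y-G)^2\ge\operatorname{Var}(Y-G)$, it suffices to bound this variance. Both variables may therefore be translated to have median zero. A median is within one standard deviation of the mean, so
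$$\int|s|b_s\,\mathrm ds=\tfrac12\mathbb EY^2\le\operatorname{Var}Y,\qquad\int|t|a_t\,\mathrm dt\le\operatorname{Var}G.$$
Put $v:=\operatorname{Var}Y+\operatorname{Var}G$, and split Hoeffding's identity $\operatorname{Cov}(Y,G)=\iint\chi$ into three parts.

- Use $\chi\le a_t$ where $|s|<\sqrt\alpha|t|$, and $\chi\le b_s$ where $|t|<\sqrt\alpha|s|$. These regions contribute at most $2\sqrt\alpha\,v$.
- In the remaining region, $|s|$ and $|t|$ are within a factor $\alpha^{-1/2}$ of each other. If $s\notin\mathcal I$, use $\chi\le\alpha(a_t+b_s)$. This contributes at most $2\sqrt\alpha\,v$.
- In the same region, if $s\in\mathcal I$, use $\chi\le b_s$. By (5), this contributes at most $2\alpha^{-1/2}\int_{\mathcal I}\pi$.

Thus $\operatorname{Var}(Y-G)\ge(1-8\sqrt\alpha)v-4\alpha^{-1/2}\int_{\mathcal I}\pi$, and $v\ge\operatorname{Var}Y$ concludes. ∎

*Proof of Proposition 1.* Write $U:=U_V$ and $D:=\Pi_{V^\perp}B$. Pick a point $x_Q$ in each slice, and set $\bar f(x):=g(B^\top x_Q+B^\top\Pi_Ux)$ when $\Pi_Vx\in Q$.

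The functions $f$ and $\bar f$ are compared first. The arguments of $g$ in $f(X)$ and $\bar f(X)$ differ by
$$e:=B^\top(\Pi_VX-x_Q)+D^\top(I-\Pi_U)X.$$
The unbounded slice has probability at most $k\lambda^2$. Outside it, the first term has norm at most $\sqrt k\lambda$. The second term has expected norm at most $\sqrt k\lambda$. Markov's inequality gives $\mathbb P(\|e\|>\sqrt\lambda)\le3k\sqrt\lambda$.

If exactly one of $f(X)$ and $\bar f(X)$ exceeds $t$, then $B^\top X$ is within $\|e\|$ of $\partial\{g>t\}$. By tameness and (1), this has probability at most $(\Gamma+3k)\sqrt\lambda\le\epsilon/4$. Integration over $t\in[0,1]$ gives $\mathbb E|f(X)-\bar f(X)|\le\epsilon/4$, whence $\mathcal R(\bar f)\le\mathcal R(f)+\epsilon/2$. Then (4) yields
$$\mathcal R(\bar f)\le\mathcal R_V/(1+\mu)\le(1-\mu/2)\mathcal R_V=(1-16\sqrt\alpha)\mathcal R_V.$$

Apply Lemma 1 under each $\mathbb P_Q$ with $G=\bar f(X)$, and call $\mathcal I_Q$ the corresponding set of thresholds. Summing over the slices,
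$$\sum_Q\mathbb P(Q)\int_{\mathcal I_Q}\pi_Q\ge2\alpha\,\mathcal R_V.$$
The total mass of (2) is
$$\Theta:=\sum_Q\mathbb P(Q)\,\mathbb E_Q|Y-Y'|^p\in[\mathcal R_V,2\mathcal R_V]. \tag{6}$$
Hence $s\in\mathcal I_Q$ with probability at least $\alpha$.

It remains to check (3) when $s\in\mathcal I_Q$. Let $t$ be a witness, and write $a=a_t$, $b=b_s$, $E=E_{Q,s}$ and $\nu=\nu_{Q,s}$. Both $a$ and $b$ are positive. Under $\mathbb P_Q$, the vector $\Pi_{V^\perp}X$ has law $\gamma$, so $\nu\le\gamma/b$.

The less probable of $\{G>t\}$ and $\{G\le t\}$ has the form $\{\Pi_{V^\perp}X\in A'\}$, with $\gamma(A')=a$. By tameness, $A'$ and its complement are cylinders over $\Gamma$-regular subsets of $U$. The choice of $t$ means that
$$b\,|\nu(A')-a|>\alpha(a\vee b).$$
If $\nu(A')>a$, take $A=A'$; the display gives $b>\alpha a$. Otherwise, let $A$ be the complement of $A'$; the display gives $ab>\alpha a$, so $b>\alpha$. In both cases $\nu(A)>\gamma(A)+\alpha$ and $b>\alpha\gamma(A)$. Together with $\nu\le\gamma/b$, this proves (3). ∎

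**Lemma 2.** *There is an even integer $m=O(k^2\Gamma^2\alpha^{-4})$ with the following property. For every nonempty $\Gamma$-regular $A_0\subset\mathbb R^j$ with $j\le k$, there is a polynomial $P\ge1_{A_0}$ of degree at most $m$ such that $\int P\,\mathrm d\gamma\le\gamma(A_0)+\alpha/4$.*

*Proof.* Let $\rho:=\alpha/(8\Gamma)$ and $F(z):=(1-\operatorname{dist}(z,A_0)/\rho)_+$. Then $1_{A_0}\le F\le1$, the function $F$ is $\rho^{-1}$-Lipschitz, and $\int F\,\mathrm d\gamma\le\gamma(A_0)+\alpha/8$.

Let $\xi\in\mathbb R^j$ have independent coordinates with density proportional to $(\sin(x/4)/x)^4$. Their characteristic function vanishes outside $[-1,1]$, and $\mathbb E\|\xi\|\le C_0\sqrt k$ for an absolute constant $C_0\ge1$. Put $\varsigma:=\alpha\rho/(32C_0\sqrt k)$ and $F_1(z):=\mathbb EF(z+\varsigma\xi)$, so that $|F_1-F|\le\alpha/32$.

The function $F_1$ is bounded by one, and its spectrum lies in the ball of radius $\Lambda:=\sqrt k/\varsigma=256C_0k\Gamma/\alpha^2$. By Bernstein's inequality, its derivatives of order $m$ in any unit direction are bounded by $\Lambda^m$. Let $P_1$ be its Taylor polynomial of degree $m-1$ at the origin, and set
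$$P(z):=P_1(z)+(\Lambda\|z\|)^m/m!+\alpha/32.$$
For even $m$, this is a polynomial satisfying $F\le P\le F+\alpha/16+2(\Lambda\|z\|)^m/m!$.

Take for $m$ the least even integer above $8e^2\Lambda^2$. Then $\int\|z\|^m\mathrm d\gamma\le(2m)^{m/2}$ and $m!\ge(m/e)^m$. The last term therefore has integral at most $2^{1-m}\le\alpha/16$. ∎

*Proof of Proposition 3.* (i) Affine preimages of convex sets are convex, and the boundary of a Boolean combination lies in the union of the boundaries. The Gaussian surface area of a convex subset of $\mathbb R^j$ is at most $4j^{1/4}$ (Ball, 1993). The signed distance to the boundary of a convex set has convex sublevel sets. The coarea formula thus bounds the measure of the $\rho$-neighborhood of that boundary by $8j^{1/4}\rho$. For a halfspace, the bound is $\rho$.

(ii) The real exponential field is o-minimal (Wilkie, 1996). Two standard consequences are used (van den Dries, 1998). The sets $Z:=\partial\{g_\vartheta\circ T>t\}\subset\mathbb R^j$ are Lebesgue-null, and their sections by affine subspaces have at most $N$ connected components, with $N$ independent of all parameters.

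The rest is the classical grid argument (see Yomdin and Comte, 2004). For $\rho\le1$, take a grid of mesh $\rho$ with no vertex in $Z$. For each closed grid cube meeting $Z$, select a face of least dimension $i\ge1$ that meets $Z$. The relative boundary of this face avoids $Z$. Its relative interior therefore contains a whole component of the section of $Z$ by the affine span of the face.

Near a given unit cube there are $O_k(\rho^{i-j})$ such spans of dimension $i$, and each face belongs to at most $2^j$ cubes. Hence $O_k(N\rho^{1-j})$ nearby grid cubes meet $Z$, and the $\rho$-neighborhood of $Z$ has volume $O_k(N\rho)$ in the unit cube. Summing over unit cubes against the Gaussian density gives $\Gamma=O_k(N)$. The case $\rho>1$ is trivial. ∎

### A.2. Empirical tail-moments

Gaussian hypercontractivity states that $\|P\|_{L^4(\gamma)}\le3^{m/2}\|P\|_\gamma$ when $\deg P\le m$. By Hölder's inequality, it implies $\|P\|_\gamma\le3^m\|P\|_{L^1(\gamma)}$.

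*Proof of Proposition 2.* One may assume that the ambient dimension is at least $r_1$. With the final weights, $\int\psi P\,\mathrm d\gamma=\hat m(P)$ whenever $\deg P\le m$. Hence
$$\|\psi\|_\gamma^2=\hat m(\psi)\le\hat m(\psi^2)^{1/2}\le L_2^{1/2}\|\psi\|_\gamma.$$
It follows that
$$\operatorname{tr}\mathcal G\le m\|\psi\|_\gamma^2\le mL_2, \tag{7}$$
so that $\dim S_2\le c^{-2}$ and $\dim S\le r$.

*The good event.* Let $A$ be as in (3) and $I:=\{i:x_i\in A\}$. Write $\hat m_I$ for the part of $\hat m$ indexed by $I$. By Chebyshev's inequality,
$$|I|/n\ge\gamma(A)+7\alpha/8 \tag{8}$$
except with probability $16/(n\alpha^2)\le1/8$.

Let $\mathbf h(x)$ be the vector of Hermite polynomials of degree at most $m$ in $\Pi_{U^\perp}x$. It has at most $(d+1)^m$ entries. Under $\gamma(\cdot\mid A)$, the projection $\Pi_{U^\perp}x$ is standard Gaussian. Therefore (3) and hypercontractivity give
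$$\int_A\mathbf h\mathbf h^\top\mathrm d\nu\preceq\alpha^{-1}\mathrm{Id},\qquad\int_A\|\mathbf h\|^4\mathrm d\nu\le\alpha^{-1}(3d+3)^{2m}.$$
By Chebyshev's inequality, the empirical version of the first matrix is within $\alpha^{-1}$ of it in Frobenius norm, except with probability at most $1/8$. In that case, for any weights in $[0,1]$,
$$\hat m_I(P^2)\le(2/\alpha)\|P\|_\gamma^2\quad\text{for every polynomial }P\text{ in }\Pi_{U^\perp}x\text{ with }\deg P\le m. \tag{9}$$

The rest of the proof is deterministic under (8) and (9). One observation is used twice. Suppose that every score $\sigma$ of a stage satisfies $\hat m_{I'}(\sigma)\le(\alpha/8)\hat m(\sigma)$ for some set $I'$. Then $I'$ bears at most a fraction $\alpha/8$ of each loss of weight, so $\hat m_{I'}(1)$ decreases by at most $\alpha/8$ during the stage.

*Stage (a).* The score can be written $\sum_{j\le r_1}\langle e_j,x\rangle^2$, for any basis $(e_j)$ of the leading eigenspace that is orthonormal for the form $v\mapsto\hat m(\langle v,x\rangle^2)$. In particular $\hat m(\sigma)=r_1$ and $\|e_j\|^2\le1/L_1$.

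Choose such a basis with all but at most $k$ of its vectors in $U^\perp$. By (9), each vector in $U^\perp$ contributes at most $2/(\alpha L_1)=\alpha/16$ to $\hat m_I(\sigma)$. Each of the others contributes at most one. Hence $\hat m_I(\sigma)\le k+\alpha r_1/16\le\alpha r_1/8$. At the end of the stage, $\hat m_I(1)\ge\gamma(A)+3\alpha/4$.

If $\|\Pi_{S_1}u\|\ge1/2$ for a unit vector $u\in U$, the proof is complete, since $c\le1/2$. Otherwise, the symmetric operator $\Pi_U\Pi_{S_1^\perp}$ on $U$ has eigenvalues at least $3/4$. Each unit vector $u\in U$ can then be written $u=\Pi_Uv=v-\Pi_{U^\perp}v$, with $v\in S_1^\perp$ and $\|v\|\le4/3$. The stopping rule and (9) yield
$$\hat m_I(\langle u,x\rangle^2)\le2(4/3)^2(L_1+2/\alpha)\le8L_1.$$
Thus $\hat m_I(\|\Pi_Ux\|^2)\le8kL_1$. By Markov's inequality, the set $I':=\{i\in I:\|\Pi_Ux_i\|^2\le64kL_1/\alpha\}$ satisfies $\hat m_{I'}(1)\ge\gamma(A)+5\alpha/8$.

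*Stage (b).* Expand a polynomial of degree at most $m$ as $P(x)=\sum_ah_a(\Pi_Ux)P_a(\Pi_{U^\perp}x)$, so that $\|P\|_\gamma^2=\sum_a\|P_a\|_\gamma^2$. At the points indexed by $I'$, the Cauchy–Schwarz inequality gives $P^2\le H\sum_aP_a^2$. By (9),
$$\hat m_{I'}(P^2)\le(2H/\alpha)\|P\|_\gamma^2=(\alpha/8)L_2\|P\|_\gamma^2.$$
The observation applies again, and the final weights satisfy $\hat m_{I'}(1)\ge\gamma(A)+\alpha/2$.

*Stage (c).* Let $P$ be the polynomial of Lemma 2, viewed as a function of $\Pi_Ux$. Since $P\ge1_A$ and $\hat m(1)\le1$,
$$\operatorname{Cov}_\gamma(\psi,P)=\hat m(P)-\hat m(1)\int P\,\mathrm d\gamma\ge\alpha/4.$$
Moreover, $P\ge0$ and $\int P\,\mathrm d\gamma\le1$, because $\gamma(A)\le1-\alpha$. Hence $\|P\|_\gamma\le3^m$. The Gaussian Poincaré inequality and Jensen's inequality now give
$$\operatorname{tr}(\Pi_U\mathcal G)\ge\operatorname{Var}_\gamma\big(\mathbb E_\gamma(\psi\mid\Pi_Ux)\big)\ge\frac{\alpha^2}{16\cdot9^m}=2k\beta.$$
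Some unit vector $u\in U$ therefore satisfies $u^\top\mathcal Gu\ge2\beta$. By (7), $u^\top\mathcal Gu\le\beta+mL_2\|\Pi_{S_2}u\|^2$, so $\|\Pi_{S_2}u\|\ge c$. ∎

### A.3. Consistency

Fix $f=g(B^\top\cdot)$. Call a matrix $M$ with $d$ rows *admissible* if $\|(I-BB^\top)M\|\le1$, and define
$$\Sigma_M:=(I_k+B^\top MM^\top B)^{-1},\qquad\Psi(M):=\det(\lambda^2I_k+\Sigma_M)\in[\lambda^{2k},2^k].$$
The ridge regression identity reads
$$z^\top\Sigma_Mz=\min_a\big\{\|z-B^\top Ma\|^2+\|a\|^2\big\}. \tag{10}$$
The next lemma shows that step 3 contracts the volume $\Psi$ with a probability that does not depend on the precision already reached.

**Lemma 3.** *There is $q_0=q_0(k,r,c)>0$ such that the following holds. Let $M\in\mathbb R^{d\times k}$ be admissible with range $V$, and let $S\subset V^\perp$ have dimension at most $r$. Suppose that $\|\Pi_Su\|\ge c$ for a unit vector $u\in U_V$. Then, with probability at least $q_0$, the matrix $M':=[M,O]\Xi$ is admissible and $\Psi(M')\le(1-c^2/4)\Psi(M)$.*

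*Proof.* Fix $\eta\in(0,1/2]$, depending only on $k$ and $c$, such that
$$(1-\eta)^{-4k}(1+2\eta)^{k-1}(1+2\eta-c^2/2)\le1-c^2/4. \tag{11}$$
Put $\tilde M:=[M,O]$, $\tilde E:=(I-BB^\top)\tilde M$ and $W:=(\tilde E^\top\tilde E+\eta I)^{-1/2}$. Then $\|\tilde EW\|\le1$. Since $\|\tilde E\|^2\le2$, the eigenvalues of $W$ lie in $[3^{-1/2},\eta^{-1/2}]$.

*An ideal update.* A change of variable in (10) gives
$$z^\top\Sigma_{\tilde MW}z=\min_a\big\{\|Bz-\tilde Ma\|^2+\eta\|a\|^2\big\}.$$
Let $a_0$ attain the minimum in (10) for $M$, and set $e:=Bz-Ma_0$. By admissibility,
$$\operatorname{dist}(Bz,V)^2\le\|e\|^2\le\|z-B^\top Ma_0\|^2+\|a_0\|^2=z^\top\Sigma_Mz. \tag{12}$$
The choice $a=(a_0,O^\top e)$ then yields, for all $z$,
$$z^\top\Sigma_{\tilde MW}z\le\operatorname{dist}(Bz,V+S)^2+2\eta\,z^\top\Sigma_Mz. \tag{13}$$

*Reduction to $k$ columns.* The matrix $T:=B^\top\tilde MW$ has $k$ rows. There is therefore a matrix $K$ with $k$ orthonormal columns such that $TKK^\top=T$. Consider the event
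$$\|\Xi-(1-\eta)WK\|\le\eta/4.$$
The center of this ball has norm at most $\eta^{-1/2}$, so the event has probability at least some $q_0(k,r,c)>0$. On it, $\Xi=(1-\eta)W(K+\Delta)$ with $\|\Delta\|\le\eta$. Hence $\|\tilde E\Xi\|\le1$, and $M'$ is admissible.

Moreover, $B^\top M'=(1-\eta)TK(I_k+K^\top\Delta)$. It follows that $B^\top M'M'^\top B\succeq(1-\eta)^4TT^\top$, and so
$$\Sigma_{M'}\preceq(1-\eta)^{-4}\Sigma_{\tilde MW}. \tag{14}$$

*The volume.* Let $\Omega:=\lambda^2I_k+\Sigma_M$, and define $\Omega'$ likewise from $M'$. By (12)–(14), every eigenvalue of $\Omega^{-1}\Omega'$ is at most $(1-\eta)^{-4}(1+2\eta)$.

By the definition of $U_V$, one has $u=\Pi_{V^\perp}Bz$ for some $z$ with $\|z\|\le1/\lambda$. For this $z$, (12) gives $z^\top\Sigma_Mz\ge1\ge\lambda^2\|z\|^2$, whence $z^\top\Sigma_Mz\ge z^\top\Omega z/2$. In addition,
$$\operatorname{dist}(Bz,V+S)^2=1-\|\Pi_Su\|^2\le(1-c^2)\,z^\top\Sigma_Mz.$$
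Then (13) and (14) give $z^\top\Omega'z\le(1-\eta)^{-4}(1+2\eta-c^2/2)\,z^\top\Omega z$. This bounds the smallest eigenvalue of $\Omega^{-1}\Omega'$. Multiplying the eigenvalues and using (11) ends the proof. ∎

*Proof of Theorem 1.* Suppose first that $Y\in[0,1]$. Choose $f\in\mathcal F(k,\Gamma)$ with $\mathcal R(f)\le\mathrm{opt}+\epsilon$. After truncation, $f$ takes values in $[0,1]$. Call $V$ *accurate* if (4) fails.

*One round.* Condition on the past, and suppose that $M$ is admissible while its range $V$ is not accurate. Without the limit on observations, step 1 draws $(Q,s)$ exactly from (2). Each trial uses at most $2J$ observations on average, and is accepted with probability $\Theta>\epsilon$ by (4) and (6). By Wald's identity and Markov's inequality, the limit is exceeded with probability at most $J\theta/(2n\epsilon)\le\alpha/4$.

Next, $\pi_Q(s)\le2\mathbb P_Q(E_{Q,s})$, and $\pi_Q$ vanishes outside $[0,1]$. The pairs such that $\mathbb P(Q)\mathbb P_Q(E_{Q,s})<\theta$ thus have probability at most $2\theta J/\epsilon=\alpha/2$. Proposition 1 then shows that, with probability at least $\alpha/4$, step 1 returns a pair whose tail law is informative about $U_V$ and whose tail event has unconditional probability at least $\theta$.

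The coin selects $E_{Q,s}$ with probability $1/2$. The first $n$ observations in the tail event then give independent draws from $\nu_{Q,s}$. By Markov's inequality, they arrive within the limit except with probability $1/4$. The conclusion of Proposition 2 also fails with probability at most $1/4$. By Lemma 3, the round preserves admissibility and multiplies $\Psi$ by at most $1-c^2/4$ with probability at least $q:=\alpha q_0/16$.

*The runs.* The matrix $M=0$ is admissible. By the choice of $\ell$, a sequence of $\ell$ contractions would give $\Psi<\lambda^{2k}$, which is impossible. A run therefore records an accurate subspace with probability at least $q^\ell$. Take $\lceil q^{-\ell}\log(2/\delta)\rceil$ runs, so that an accurate subspace is recorded with probability at least $1-\delta/2$. Since $q$ depends only on $(k,\Gamma,\mu)$ and $\ell=O_{k,\Gamma,\mu}(\log(2/\epsilon))$, the factor $q^{-\ell}$ is polynomial in $2/\epsilon$.

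*Selection.* Let $N_*$ be the number of recorded subspaces. There are at most $N_*(1+1/\lambda)^J$ candidate functions. By Hoeffding's inequality, a sample of size $\lceil\epsilon^{-2}\log(4N_*(1+1/\lambda)^J/\delta)\rceil$ estimates all their risks within $\epsilon$, with probability at least $1-\delta/2$. Rounding values to multiples of $\lambda$ increases a risk by at most $2\lambda\le\epsilon$. Thus, with probability at least $1-\delta$,
$$\mathcal R(\hat f)\le(1+\mu)\mathcal R(f)+4\epsilon\le(1+\mu)\,\mathrm{opt}+6\epsilon.$$

For each subspace, the empirical minimizer is computed slice by slice. Each round costs a fixed polynomial in $n$, $r$ and $1/\theta$. The total cost is therefore $d^{O(m)}(2/\epsilon)^{C_2}\log^2(2/\delta)$. Replacing $\epsilon$ by $\epsilon/6$ settles the bounded case. If $p=1$ and $Y\in\{0,1\}$, each slice has an optimal constant in $\{0,1\}$, so the candidates may be restricted to these two values.

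*Unbounded responses.* Let $\mathbb EY^4\le1$, and let $\bar Y$ be the truncation of $Y$ to $[-y_*,y_*]$, with $y_*:=10/\epsilon$. Then $\mathbb E(Y-\bar Y)^2\le y_*^{-2}$. Truncation is $1$-Lipschitz and preserves $\mathcal F(k,\Gamma)$, so the optimal risk for $\bar Y$ is at most $\mathrm{opt}\le1$.

Rescale $\bar Y$ to $[0,1]$ and apply the bounded case with accuracy $\epsilon/(2(2y_*)^p)$. After scaling back,
$$\mathbb E|\bar Y-\hat f(X)|^p\le(1+\mu)\,\mathrm{opt}+\epsilon/2\le3.$$
By the triangle inequality in $L^p$, replacing $\bar Y$ by $Y$ adds at most $5/y_*=\epsilon/2$. ∎

## References

Aghbalou, A., Portier, F., Sabourin, A., Zhou, C., 2024. Tail inverse regression: dimension reduction for prediction of extremes. *Bernoulli* 30.

Awasthi, P., Balcan, M.-F., Long, P., 2017. The power of localization for efficiently learning linear separators with noise. *J. ACM* 63.

Ball, K., 1993. The reverse isoperimetric problem for Gaussian measure. *Discrete Comput. Geom.* 10.

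Bousebata, M., Enjolras, G., Girard, S., 2023. Extreme partial least-squares. *J. Multivariate Anal.* 194.

Chen, S., Klivans, A., Meka, R., 2021. Learning deep ReLU networks is fixed-parameter tractable. *FOCS*.

Daniely, A., 2015. A PTAS for agnostically learning halfspaces. *COLT*.

Diakonikolas, I., Kane, D., Nelson, J., 2010. Bounded independence fools degree-2 threshold functions. *FOCS*.

Diakonikolas, I., Kane, D., Stewart, A., 2018. Learning geometric concepts with nasty noise. *STOC*.

Diakonikolas, I., Goel, S., Karmalkar, S., Klivans, A., Soltanolkotabi, M., 2020. Approximation schemes for ReLU regression. *COLT*.

Diakonikolas, I., Kane, D., Kongsgaard, D., Li, J., Tian, K., 2021a. List-decodable mean estimation in nearly-PCA time. *NeurIPS*.

Diakonikolas, I., Kane, D., Kontonis, V., Tzamos, C., Zarifis, N., 2021b. Agnostic proper learning of halfspaces under Gaussian marginals. *COLT*.

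Diakonikolas, I., Kane, D., Pittas, T., Zarifis, N., 2021c. The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. *COLT*.

Diakonikolas, I., Kane, D., Ren, L., 2023. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. *ICML*.

Diakonikolas, I., Iakovidis, G., Kane, D., Ren, L., 2025a. Algorithms and SQ lower bounds for robustly learning real-valued multi-index models. arXiv:2505.21475.

Diakonikolas, I., Iakovidis, G., Kane, D., Zarifis, N., 2025b. Robust learning of multi-index models via iterative subspace approximation. arXiv:2502.09525.

Diakonikolas, I., Diakonikolas, J., Wang, P., Zarifis, N., 2026a. Learning positive linear combinations of ReLUs in fully polynomial time. arXiv:2610.32940.

Diakonikolas, I., Iakovidis, G., Kane, D., Ma, M., 2026b. Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264.

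Diakonikolas, I., Kane, D., Ma, M., 2026c. Robust learning of multi-index models under logconcave distributions via weak partial learners. arXiv:2610.41961.

Girard, S., Pakzad, C., 2024. Functional Extreme-PLS. arXiv:2410.05517.

Guo, A., Vijayaraghavan, A., 2025. Agnostic learning of arbitrary ReLU activation under Gaussian marginals. *COLT*. arXiv:2411.14349.

Li, K.-C., 1991. Sliced inverse regression for dimension reduction. *J. Amer. Statist. Assoc.* 86.

Rio, E., 1993. Covariance inequalities for strongly mixing processes. *Ann. Inst. H. Poincaré Probab. Statist.* 29.

van den Dries, L., 1998. *Tame Topology and O-minimal Structures*. Cambridge University Press.

Wang, P., Zarifis, N., Diakonikolas, I., Diakonikolas, J., 2025. Robustly learning monotone single-index models. *NeurIPS*.

Wilkie, A., 1996. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. *J. Amer. Math. Soc.* 9.

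Yomdin, Y., Comte, G., 2004. *Tame Geometry with Application in Smooth Analysis*. Springer.

Zheng, Z., 2026. Polynomial learning of positive ReLU networks under Gaussian inputs. arXiv:2610.25116.
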